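\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\PP}{\mathbb P_{\!\sigma}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bfe}{\boldsymbol e}
\newcommand{\wh}{\widehat}
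\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\rd}{\,\mathrm d}
\DeclareMathOperator{\mdiv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\title[Almost sure regularity by one noise component]{Almost Sure Regularity of the Navier--Stokes Equations\\ under a Conservative Linear Noise on One Component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the three-dimensional incompressible Navier--Stokes equations on the torus with a linear noise which depends only on the vertical velocity and enters only the vertical momentum equation. For an explicit Stratonovich noise of order three, we prove that strong solutions are global \emph{almost surely}, for all $H^1$ data, all square-integrable forces and \emph{every} intensity, however small. Leray--Hopf solutions become strong immediately. The noise conserves the energy and every Sobolev norm, and it vanishes on an infinite-dimensional subspace. A single Brownian motion suffices if the order is raised to eleven. We also show that the one-component It\^o noise of Brandt and Kukavica, at intensity $\beta$, gives global solutions with probability $1-O(\beta^{-1/10})$ for arbitrary $H^1$ data. This answers a question of these authors.
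\end{abstract}

\subjclass[2020]{35Q30, 60H15, 60H50, 76D05}
\keywords{Stochastic Navier--Stokes equations, regularization by noise, degenerate noise, one-component regularity, white noise dispersion}

\maketitle

\section{Introduction}\label{sec:intro}

It is not known whether strong solutions of the unforced three-dimensional Navier--Stokes equations can break down. One way to probe this problem is to look for modifications of the equations which exclude blow-up while changing as little as possible. Brandt and Kukavica \cite{BK} recently proposed to confine such modifications to one component of the velocity. With $\PP$ the Leray projection and $\cB(u)=\PP[(u\cdot\nabla)u]$, they studied
\begin{equation}\label{eq:ito}
 \rd u=[\nu\Delta u-\cB(u)]\rd t+\beta\,\PP(u_3\bfe_3)\rd W_t
\end{equation}
on $\T^3$. They showed that the solution is global with probability tending to one as $\beta\to\infty$, provided that the datum has no component in the kernel of the noise. For general data, they obtained the same conclusion with a superlinear coefficient depending on a Sobolev norm.

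These results have three restrictions. The intensity must be large, and blow-up is not excluded on an event of small probability. The linear noise is restricted to special data. Finally, the mechanism is the damping hidden in the It\^o correction, and the energy balance of the fluid is lost. We show that a linear one-component noise can be free of all three.

\subsection*{A conservative model}
Our main example is
\begin{equation}\label{eq:third}
 \rd u=[\nu\Delta u-\cB(u)+f]\rd t+\beta\sum_{j,k,l=1}^3\PP(\del_j\del_k\del_lu_3\,\bfe_3)\circ\rd W^{jkl}_t,
\end{equation}
where $f$ is a given force and the $W^{jkl}$ are independent real Brownian motions. By symmetry, only ten combinations of them occur. The noise operators are skew-adjoint Fourier multipliers, so they turn the phases of certain Fourier coefficients and leave all moduli unchanged. In particular, strong solutions satisfy the deterministic energy equality
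\begin{equation}\label{eq:energy}
 \norm{u(t)}_2^2+2\nu\int_0^t\norm{\nabla u}_2^2\rd t'=\norm{u_0}_2^2+2\int_0^t(f,u)\rd t'.
\end{equation}
The enstrophy balance is the deterministic one as well. Moreover, the noise vanishes on all divergence-free fields with $u_3=0$.

\subsection*{Can oscillation replace damping?}
The energy equality places $u_3$ in $L^2_tH^1_x$, while the one-component criteria of \cite{CGZ,HLLZ} require $L^2_tH^{3/2}_x$. In \cite{BK}, the damping and the It\^o noise make $u_3$ small. This is not what happens in \eqref{eq:third}. Instead, the nonlinearity becomes inefficient at feeding the high frequencies of $u_3$, because each triad $\xi=\eta+\zeta$ contributes to $\wh u_3(\xi)$ with a random phase $e^{i\beta\Theta\cdot W_t}$. We show that this gains more than the missing half derivative, using no information on the solution other than \eqref{eq:energy}. Since the gain is a power of the frequency, the size of $\beta$ plays no role.

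\subsection*{The structure we use}
Let $\sin(\xi,\eta)$ be the sine of the angle between $\xi$ and $\eta$. The difficulty is that $\Theta$ degenerates for nearly collinear triads and for nearly vertical $\xi$, and that some interacting modes do not oscillate at all. We prove that in all cases
\[
 |\Theta|\ge|\xi|\,|\xi_h|^2\sin(\xi,\eta)\sin(\xi,\zeta).
\]
On the other hand, incompressibility bounds the coefficient of the triad in the equation for $u_3$ by $|\xi_h|\sin(\xi,\eta)$. Thus, \emph{the vertical component is weakly forced precisely where the oscillation is slow}. In addition, when one input is fixed, the slow outputs lie in two thin tubes. We estimate the slow triads by counting and the others by It\^o's formula.

\subsection*{Main results}
We treat two kinds of linear noise.

\emph{Conservative one-component noise.} For all $\nu,\beta>0$, all $u_0\in H^1$ and all $f\in L^2_{\rm loc}L^2$, the strong solution of \eqref{eq:third} is global almost surely, and every Leray--Hopf solution is strong for positive times (Theorem~\ref{thm:main}). The same holds with one Brownian motion and the coefficient $\beta\PP(p(\nabla)u_3\bfe_3)$, for almost every homogeneous polynomial $p$ of odd degree at least eleven. The proof also gives a deterministic counterpart (Proposition~\ref{prop:det}).

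\emph{It\^o one-component noise.} For arbitrary $u_0\in H^1$, the solution of \eqref{eq:ito} is global with probability at least $1-C\beta^{-1/10}$, uniformly on bounded sets of data (Theorem~\ref{thm:ito}). Whether the probability tends to one for arbitrary data was left open in \cite{BK}.

We do not obtain almost sure regularity for \eqref{eq:ito}, nor for a noise of order one.

\subsection*{Relation to previous work}
Superlinear It\^o noise can prevent blow-up almost surely \cite{BMX,HLL}; see also \cite{BFZ}. Linear noise of large intensity is known to prevent blow-up with high probability in several settings. These include scalar multiplicative noise \cite{GHV,RZZ} and the energy-conserving transport noise, for which we refer to Flandoli and Luo \cite{FL} and to the recent theorem of Agresti \cite{Agr}. Variants are studied in \cite{ABL,JR}. In these works on linear noise, the intensity is chosen in terms of the size of the data and the admissible failure probability, and all components are forced. Theorem~\ref{thm:main} needs none of this, at the price of a noise of higher order. It also allows an arbitrary force, which is of interest in view of the recent constructions of forced blow-up discussed in \cite{Bou}.

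Strong deterministic dispersion gives global regularity for data in a prescribed ball, as in the theory of rotating fluids \cite{BMN} and for odd viscosity \cite{LLS}. A stochastic version for rotating fluids is in \cite{FM}. Smoothing by non-resonance and integration by parts in time is a standard tool for dispersive equations, see \cite{BIT}. The regularizing effect of a randomly modulated dispersion is due to Debussche and Tsutsumi \cite{DT} and Chouk and Gubinelli \cite{CG}, and our use of It\^o's formula is a form of the It\^o--Tanaka trick of \cite{FGP}. Our continuation criterion is a subcritical periodic version of an argument of Chemin, Gallagher, and Zhang \cite{CGZ}, which builds on \cite{KZ,CT}. From \cite{BK} we take the polarization of the noise, the reference flow, and the polarized version of the norms of Lei and Lin \cite{LL}.

\subsection*{Organization}
Section~\ref{sec:prelim} fixes the notation and states the theorems. Section~\ref{sec:local} reduces both models to random PDEs and proves continuation criteria. The conservative noise is treated in Section~\ref{sec:cons} and the It\^o noise in Section~\ref{sec:ito}. These two sections are independent of each other.

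\section{Preliminaries and main results}\label{sec:prelim}

\subsection{Function spaces and conventions}
The torus $\T^3=(\R/2\pi\Z)^3$ carries the normalized measure, so that $\norm g_2^2=\sum_\xi|\wh g(\xi)|^2$. Frequencies range over $\Z^3_*=\Z^3\setminus\{0\}$, and $\xi=(\xi_h,\xi_3)$. The dot product on complex vectors is bilinear. For mean-zero $g$, we put $\norm g_{H^s}^2=\sum|\xi|^{2s}|\wh g(\xi)|^2$. The spaces of real, mean-zero, divergence-free fields are denoted by $H^s_\sigma$ and $L^2_\sigma$. The projection $\PP$ has the symbol $P_\xi=\mathrm{Id}-\xi\otimes\xi/|\xi|^2$ and removes the mean. For $\cB(a,a')=\PP[(a\cdot\nabla)a']$ with divergence-free $a$, we have
\begin{equation}\label{eq:Bhat}
 \wh{\cB(a,a')}(\xi)=iP_\xi\sum_{\eta+\zeta=\xi}(\wh a(\eta)\cdot\xi)\,\wh{a'}(\zeta).
\end{equation}
We abbreviate
\[
 E=\norm{\nabla u}_2^2,\qquad D=\norm{\Delta u}_2^2,\qquad E_h=\norm{\nabla_hu}_2^2,\qquad D_h=\norm{\nabla\nabla_hu}_2^2 .
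\]

\begin{lem}[Convection estimates]\label{lem:conv}
For divergence-free mean-zero fields and $s>\frac32$,
\begin{gather}
 \norm{\cB(u)}_{H^{-1/2}}\le CE,\qquad
 \norm{\cB(a,a')}_2\le C\norm{\nabla a}_2\norm{\nabla a'}_2^{1/2}\norm{\Delta a'}_2^{1/2},\label{eq:conv1}\\
 |(\cB(u),\Delta_hu)|\le C_s\norm{u_3}_{H^s}E_h^{1/2}(E+D_h)^{1/2},\label{eq:conv2}\\
 |(\cB(u),\Delta u)|\le CE_h^{1/2}E^{1/4}D^{3/4}.\label{eq:conv3}
\end{gather}
\end{lem}
\begin{proof}
The bounds \eqref{eq:conv1} follow from H\"older's inequality, $L^{3/2}\subset H^{-1/2}$, $H^1\subset L^6$ and $H^{1/2}\subset L^3$. Integration by parts gives
\[
 (\cB(u),\del_j^2u)=-\sum_{i,k=1}^3\int\del_ju_i\,\del_iu_k\,\del_ju_k .
\]
Since $\del_3u_3=-\mdiv_hu_h$, each product contains a horizontal derivative. Hence $|(\cB(u),\Delta u)|\le CE_h^{1/2}\norm{\nabla u}_4^2$, which implies \eqref{eq:conv3}.

For \eqref{eq:conv2}, we sum over $j\le2$. The products with $i,k\le2$ add up to
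\[
 \mdiv_hu_h\bigl(|\nabla_hu_h|^2-\det\nabla_hu_h\bigr)=-\del_3u_3\bigl(|\nabla_hu_h|^2-\det\nabla_hu_h\bigr).
\]
This sum and the products with $k=3$ are bounded by $C|\nabla u_3||\nabla_hu|^2$, whose integral is at most $C\norm{\nabla u_3}_3E_h^{1/2}D_h^{1/2}$. The remaining products have $i=3$ and $k\le2$. Choose $r>2$ with $H^{s-3/2}(\T^2)\subset L^r(\T^2)$, and let $\frac1r+\frac1q=\frac12$. The trace theorem and $H^1(\T^2)\subset L^q(\T^2)$ bound their integrals by
\[
 \norm{\nabla_hu_3}_{L^\infty_{x_3}L^r_{x_h}}\norm{\del_3u}_{L^2_{x_3}L^q_{x_h}}E_h^{1/2}\le C_s\norm{u_3}_{H^s}(E+D_h)^{1/2}E_h^{1/2}.\qedhere
\]
\end{proof}

\subsection{The one-component geometry}
Following \cite{BK}, we put
\[
 \pi_\xi=P_\xi\bfe_3,\qquad\mu_\xi=|\pi_\xi|^2=|\xi_h|^2/|\xi|^2 .
\]
Let $R_\xi$ be the orthogonal projection onto $\mathbb C\pi_\xi$, which is zero if $\xi_h=0$, and let $S_\xi=P_\xi-R_\xi$. The corresponding multipliers $\cR$ and $\cS$ give the poloidal and the toroidal part of a field. If $u$ is divergence-free, then $\wh u_3(\xi)=\pi_\xi\cdot\wh u(\xi)$. Consequently, $(\cS u)_3=0$, and the operator $Ku=\PP(u_3\bfe_3)$ has the symbol $\mu_\xi R_\xi$.

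\subsection{The stochastic models}
We work on a filtered probability space satisfying the usual conditions. A \emph{phase} is an odd map $\varphi\colon\Z^3_*\to\R^J$. Given a phase, let $\Lambda_j$ be the multiplier with symbol $i\varphi_j(\xi)R_\xi$. For a $J$-dimensional Brownian motion $W$ and a deterministic force $f\in L^2_{\rm loc}([0,\infty);L^2_\sigma)$, we consider
\begin{equation}\label{eq:cons}
 \rd u=[\nu\Delta u-\cB(u)+f]\rd t+\beta\sum_{j=1}^J\Lambda_ju\circ\rd W^j_t .
\end{equation}
If $p$ is a real homogeneous polynomial of odd degree, then $u\mapsto\PP(p(\nabla)u_3\bfe_3)$ is of this form, with $\varphi(\xi)=\pm\mu_\xi p(\xi)$. In particular, \eqref{eq:third} corresponds to $\varphi(\xi)=-\mu_\xi\,\xi^{\otimes3}\in\R^{27}$.

\begin{defn}[Solutions]\label{def:sol}
Initial data are deterministic, and \eqref{eq:ito} and \eqref{eq:cons} are understood as stochastic differential equations for each Fourier coefficient. A \emph{strong solution} up to a stopping time $\tau$ is an adapted solution with paths in $C([0,\tau);H^1_\sigma)\cap L^2_{\rm loc}([0,\tau);H^2_\sigma)$. The lifetime of the maximal strong solution is denoted by $\tau_*$.

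A \emph{Leray--Hopf solution} of \eqref{eq:cons} is an adapted solution with paths in $C_w([0,\infty);L^2_\sigma)\cap L^2_{\rm loc}([0,\infty);H^1_\sigma)$ such that, almost surely,
\[
 \norm{u(t)}_2^2+2\nu\int_{t_0}^t\norm{\nabla u}_2^2\rd t'\le\norm{u(t_0)}_2^2+2\int_{t_0}^t(f,u)\rd t',\qquad t\ge t_0,
\]
for $t_0=0$ and for almost every $t_0>0$.
\end{defn}

Write $\sin(\xi,\eta)=|\xi\times\eta|/(|\xi||\eta|)$. A \emph{triad} is a tuple $(\xi,\eta,\zeta,\eps,\eps')$ with $\xi=\eta+\zeta$ in $\Z^3_*$ and $\eps,\eps'\in\{0,1\}$. Its \emph{resonance vector} is
\[
 \Theta=\eps\varphi(\eta)+\eps'\varphi(\zeta)-\varphi(\xi)\in\R^J .
\]

\begin{defn}[Non-resonance]\label{def:nr}
A phase is \emph{non-resonant} if there are $\kappa,N_0>0$ such that
\begin{equation}\label{eq:nr}
 |\Theta|\ge\kappa\,|\xi|\,|\xi_h|^2\sin(\xi,\eta)\sin(\xi,\zeta)
\end{equation}
for all triads with $|\xi|\ge N_0$ and $\min\{|\eta|,|\zeta|\}\le2|\xi|^{8/5}$.
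\end{defn}

\subsection{Main results}

\begin{thm}[Conservative one-component noise]\label{thm:main}
Let $\nu,\beta>0$ and $f\in L^2_{\rm loc}([0,\infty);L^2_\sigma)$. Consider \eqref{eq:cons} with a non-resonant phase. This includes
\begin{enumerate}[(i)]
 \item the third-order noise in \eqref{eq:third};
 \item the noise $\beta\PP(p(\nabla)u_3\bfe_3)\circ\rd W_t$ with one Brownian motion, for every odd $d\ge11$ and Lebesgue-almost every real homogeneous polynomial $p$ of degree $d$.
\end{enumerate}
Then the following assertions hold.
\begin{enumerate}[(a)]
 \item For every $u_0\in H^1_\sigma$, there is a unique maximal strong solution, and $\bP(\tau_*=\infty)=1$. It satisfies \eqref{eq:energy} and
 \[
  \E\int_0^T\norm{u_3}_{H^s}^2\rd t<\infty\qquad\text{for all }T<\infty\text{ and }s<\tfrac{11}7 .
 \]
 \item Every Leray--Hopf solution with $u_0\in L^2_\sigma$ belongs almost surely to $C((0,\infty);H^1_\sigma)\cap L^2_{\rm loc}((0,\infty);H^2_\sigma)$.
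\end{enumerate}
\end{thm}

\begin{rem}\label{rem:main}
(1) A homogeneous skew-adjoint differential operator with constant real coefficients has odd order. A noise of order one is invariant under the Navier--Stokes scaling. Three is therefore the lowest order at which a noise of this type becomes stronger at small scales. We do not claim that the degree eleven in (ii) is optimal.

(2) The noise in \eqref{eq:third} may be switched off on all modes with $|\xi|<N_0$, for any $N_0$ (Lemma~\ref{lem:nr}). Thus, it can be both arbitrarily weak and confined to arbitrarily small scales.

(3) The It\^o form of \eqref{eq:third} contains a drift with symbol $-\frac12\beta^2\mu_\xi^2|\xi|^6R_\xi$. In the balance of every Sobolev norm, it is cancelled exactly by the quadratic variation of the noise, so it provides no dissipation.
\end{rem}

The limit of \eqref{eq:ito} for large $\beta$ is the reduced system
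\begin{equation}\label{eq:ref}
 \del_tb-\nu\Delta b+\cS\cB(b)=0,\qquad b(0)=\cS u_0,
\end{equation}
which has a global solution with $b_3=0$ (Lemma~\ref{lem:ref}).

\begin{thm}[It\^o one-component noise]\label{thm:ito}
Let $\nu,M>0$. There is $C=C(\nu,M)$ such that for all $u_0\in H^1_\sigma$ with $\norm{\nabla u_0}_2\le M$, all $\beta\ge1$ and all $\delta\in(0,1]$, the maximal strong solution of \eqref{eq:ito} satisfies
\[
 \bP\Bigl(\tau_*=\infty,\ \int_0^\infty\norm{u-b}_\infty^2\rd t\le\delta\Bigr)\ge1-C\delta^{-1}\beta^{-1/10}.
\]
\end{thm}

\begin{rem}
In \cite{BK}, the noise drives the solution into a small ball during an initial layer, which forces $\cS u_0$ to be small. For large $\cS u_0$, the flow $b$ keeps regenerating a poloidal part. We do not show that this part is small uniformly in time. Smallness in $L^2_tL^\infty_x$ is sufficient, and it comes from a bound on a quadratic variation (Lemma~\ref{lem:linear}).
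\end{rem}

\section{Local well-posedness and continuation}\label{sec:local}

\subsection{The noise as a random change of variables}
Let $Q_t$ be the multiplier with symbol $S_\xi+q_\xi(t)R_\xi$, where
\begin{equation}\label{eq:q}
 q_\xi(t)=e^{i\beta\varphi(\xi)\cdot W_t}\quad\text{for \eqref{eq:cons}},\qquad
 q_\xi(t)=e^{\beta\mu_\xi W_t-\frac12\beta^2\mu_\xi^2t}\quad\text{for \eqref{eq:ito}}.
\end{equation}
In both cases, $Q_t$ preserves real fields, commutes with derivatives, and is strongly continuous in $t$. In the first case, it is unitary on every $H^s_\sigma$. In the second, $q_\xi^{\pm1}$ is almost surely bounded on bounded time intervals, uniformly in $\xi$. By the product rule on each mode, $u$ is a solution if and only if $z=Q^{-1}u$ satisfies
\begin{equation}\label{eq:z}
 \del_tz-\nu\Delta z=Q_t^{-1}\bigl[f-\cB(Q_tz)\bigr],\qquad z(0)=u_0,
\end{equation}
with $f=0$ for \eqref{eq:ito}. This equation makes sense for each continuous path $W$.

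\begin{prop}[Local well-posedness]\label{prop:local}
For $u_0\in H^1_\sigma$, both models have a unique maximal strong solution. On $\{\tau_*<\infty\}$, we have $\limsup_{t\uparrow\tau_*}\norm{\nabla u(t)}_2=\infty$.
\end{prop}
\begin{proof}
Fix a path. Let $\mathcal X=C([0,T];H^1_\sigma)\cap L^2(0,T;H^2_\sigma)$, and let $L$ bound $Q^{\pm1}$ on $[0,T]$. By \eqref{eq:conv1},
\[
 \norm{Q^{-1}\cB(Qa,Qa')}_{L^2(0,T;L^2)}\le CL^3T^{1/4}\norm a_{\mathcal X}\norm{a'}_{\mathcal X}.
\]
The heat equation maps data in $H^1_\sigma$ and sources in $L^2(0,T;L^2_\sigma)$ boundedly into $\mathcal X$. The contraction principle therefore gives a unique solution of \eqref{eq:z} on an interval whose length depends only on $\nu$, $L$, $\norm{\nabla u_0}_2$ and the local $L^2L^2$-norm of $f$. Restarting gives the maximal solution and the blow-up alternative. The Picard iterates depend measurably on the past of $W$, so the solution is adapted and $\tau_*$ is a stopping time.
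\end{proof}

The stopping times $\tau_n=n\wedge\inf\{t<\tau_*:\norm{\nabla u(t)}_2\ge n\}$ satisfy $\tau_n<\tau_*$ and $\tau_n\uparrow\tau_*$.

\subsection{Energy identities and continuation criteria}
For \eqref{eq:cons}, we test \eqref{eq:z} with $z$, $-\Delta_hz$ and $-\Delta z$. Since $Q_t$ is unitary and commutes with derivatives, we obtain \eqref{eq:energy} and
\begin{equation}\label{eq:balances}
 \tfrac12E_h'+\nu D_h=(\cB(u)-f,\Delta_hu),\qquad\tfrac12E'+\nu D=(\cB(u)-f,\Delta u).
\end{equation}

\begin{lem}[Continuation]\label{lem:cont}
The following assertions hold for each path with $\tau_*<\infty$.
\begin{enumerate}[(a)]
 \item For \eqref{eq:cons}, $\int_0^{\tau_*}\norm{u_3}_{H^s}^2\rd t=\infty$ for every $s>\frac32$.
 \item For \eqref{eq:ito}, $\int_0^{\tau_*}\norm u_\infty^2\rd t=\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) By \eqref{eq:balances}, \eqref{eq:conv2}, \eqref{eq:conv3} and Young's inequality,
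\begin{equation}\label{eq:gronwall}
 E_h'\le C\norm{u_3}_{H^s}^2E_h+\nu E+C\norm f_2^2,\qquad E'+\nu D\le CE_h^2E+C\norm f_2^2 .
\end{equation}
By \eqref{eq:energy}, $E$ is integrable on $(0,\tau_*)$. If the integral in (a) were finite, the first inequality would bound $E_h$, and the second would then bound $E$. This contradicts Proposition~\ref{prop:local}.

(b) If $L$ bounds $Q^{\pm1}$ on $[0,\tau_*]$, then $\norm{Q^{-1}\cB(u)}_2\le L^2\norm u_\infty\norm{\nabla z}_2$. Testing \eqref{eq:z} with $-\Delta z$ gives $\frac{\rd}{\rd t}\norm{\nabla z}_2^2\le CL^4\norm u_\infty^2\norm{\nabla z}_2^2$, and we conclude in the same way.
\end{proof}

\section{Conservative one-component noise}\label{sec:cons}

We first verify the non-resonance condition for the two examples. We then prove a bilinear estimate for the triads and use it to bound $u_3$ in terms of the energy.

\subsection{Non-resonance}

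\begin{lem}\label{lem:nr}
The phase of \eqref{eq:third} is non-resonant, and it remains so if it is set to zero for $|\xi|<N_0$. If $d\ge11$ is odd, then for almost every homogeneous polynomial $p$ of degree $d$ there is $\kappa>0$ such that the phase $\pm\mu_\xi p(\xi)$ satisfies
\begin{equation}\label{eq:nr-d}
 |\Theta|\ge\kappa\,|\xi|^{d-10}|\xi_h|^2\sin(\xi,\eta)\sin(\xi,\zeta)
\end{equation}
for all triads with $\min\{|\eta|,|\zeta|\}\le2|\xi|^{8/5}$. In particular, it is non-resonant.
\end{lem}
\begin{proof}
Choose unit vectors $n\perp\eta$ and $n'\perp\zeta$ with $n\cdot\xi=|\xi|\sin(\xi,\eta)$ and $n'\cdot\xi=|\xi|\sin(\xi,\zeta)$. For $d\ge2$, the unit tensor $n\otimes n'\otimes(\xi/|\xi|)^{\otimes(d-2)}$ is orthogonal to $\eta^{\otimes d}$ and to $\zeta^{\otimes d}$. Pairing with it shows that, for all real $\alpha,\alpha'$,
\begin{equation}\label{eq:tensor}
 \bigl|\mu_\xi\xi^{\otimes d}-\alpha\eta^{\otimes d}-\alpha'\zeta^{\otimes d}\bigr|\ge|\xi|^{d-2}|\xi_h|^2\sin(\xi,\eta)\sin(\xi,\zeta).
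\end{equation}
For $d=3$, this proves the first assertion, with $\kappa=1$.

Next, let $p(\xi)=A\cdot\xi^{\otimes d}$, where $A$ is a standard Gaussian tensor. The law of $p$ is equivalent to Lebesgue measure on the homogeneous polynomials of degree $d$. For each triad, $\Theta=\pm A\cdot V$, where $V$ is a tensor as on the left-hand side of \eqref{eq:tensor}. The probability that $|A\cdot V|<\kappa|\xi|^{-8}|V|$ is at most $\kappa|\xi|^{-8}$. For each $\xi$, at most $C|\xi|^{24/5}$ triads have to be considered. Hence, \eqref{eq:nr-d} fails with probability at most $C\kappa\sum_\xi|\xi|^{-16/5}\le C\kappa$, and we let $\kappa\to0$.
\end{proof}

\subsection{A bilinear estimate}
The letters $N$ and $L$ denote numbers in $\{1,2,4,\dots\}$, and $\cZ_N=\{\xi\in\Z^3:N\le|\xi|<2N\}$. We put
\[
 L^*=\max\{L,N\},\qquad\gamma=N^{1/6}(L^*/L)^{1/2}\ge1,\qquad\Gamma=\min\{N\gamma^{3/2},\,L^{3/2}\gamma\}.
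\]
For $\xi\in\cZ_N$ and $m\in\cZ_L$, let
\[
 \chi=\chi(\xi,m)=|\xi_h|\sin(\xi,m),\qquad k(\xi,m)=\min\{\chi,\gamma^2/\chi\},
\]
with $k=0$ if $\chi=0$.

\begin{lem}\label{lem:bilinear}
For nonnegative sequences $a$ and $a'$,
\begin{equation}\label{eq:bilinear}
 \Bigl\lVert\sum_{m\in\cZ_L}k(\xi,m)\,a_m\,a'_{\xi-m}\Bigr\rVert_{\ell^2_\xi(\cZ_N)}\le C\,\Gamma\,\norm a_{\ell^2(\cZ_L)}\norm{a'}_{\ell^2}.
\end{equation}
Moreover, if $L\le N^{8/5}$, then
\begin{equation}\label{eq:Gamma}
 \Gamma\le N^{10/7},\qquad\Gamma\,L^*/L\le N^{5/3},\qquad\Gamma\,(L^*)^{1/2}\le N^{41/20}.
\end{equation}
\end{lem}
\begin{proof}
Since $k\le\gamma$ and $\norm a_{\ell^1(\cZ_L)}\le CL^{3/2}\norm a_{\ell^2(\cZ_L)}$, Young's convolution inequality gives \eqref{eq:bilinear} with $L^{3/2}\gamma$ in place of $\Gamma$.

For the other bound, fix $m$ and $y\ge1$. If $\xi\in\cZ_N$ and $\chi\le y$, then
\[
 \dist(\xi,\R\bfe_3)\,\dist(\xi,\R m)=|\xi|\chi\le2Ny .
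\]
Thus, $\xi$ lies within distance $(2Ny)^{1/2}$ of one of two lines, and there are at most $CN^2y$ such points in $\cZ_N$. Splitting dyadically in $\chi$, we find
\[
 \sum_{\xi\in\cZ_N}k(\xi,m)^2\le C\sum_{j\ge0}4^{-j}\gamma^2\cdot N^22^j\gamma\le CN^2\gamma^3 .
\]
By the Cauchy--Schwarz inequality in $m$, the square of the left-hand side of \eqref{eq:bilinear} is at most
\[
 \norm{a'}_{\ell^2}^2\sum_{m\in\cZ_L}a_m^2\sum_{\xi\in\cZ_N}k(\xi,m)^2 .
\]
This completes the proof of \eqref{eq:bilinear}.

If $L\le N$, then $\Gamma=\min\{N^2L^{-3/4},N^{2/3}L\}$. The geometric mean with weights $\frac47$ and $\frac37$ is $N^{10/7}$. Hence $\Gamma N^{1/2}\le N^{27/14}\le N^{41/20}$, and the second entry gives $\Gamma N/L\le N^{5/3}$. If $N\le L\le N^{8/5}$, then $\Gamma\le N^{5/4}$ and $(L^*)^{1/2}\le N^{4/5}$. This proves \eqref{eq:Gamma}.
\end{proof}

\subsection{The vertical velocity}
The next proposition is the core of the proof. Its constant depends on the solution only through the energy.

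\begin{prop}[Smoothing of the vertical velocity]\label{prop:smooth}
Let $\varphi$ be non-resonant and $s<\frac{11}7$. Let $\tau$ be a bounded stopping time, and let $u$ be an adapted solution of \eqref{eq:cons} on $[0,\tau]$. Suppose that, for a constant $\cE$,
\begin{equation}\label{eq:budget}
 \sup_{t\le\tau}\norm{u(t)}_2^2+\int_0^\tau\bigl(\norm{\nabla u}_2^2+\norm f_2^2\bigr)\rd t\le\cE\qquad\text{almost surely.}
\end{equation}
Then for every $t_0\ge0$,
\[
 \E\int_{t_0\wedge\tau}^\tau\norm{u_3}_{H^s}^2\rd t\le C\bigl(1+\norm{\nabla e^{\nu t_0\Delta}u_0}_2^2\bigr),
\]
where $C$ depends only on $\cE$, $\nu$, $\beta$, $s$, $\kappa$ and $N_0$.
\end{prop}
\begin{proof}
The implicit constants in $\lesssim$ depend only on the quantities just listed. All time integrals and suprema are restricted to $[0,\tau]$.

\emph{Step 1: The equation for the vertical velocity.} Put
\[
 z^0_\eta=S_\eta\wh z(\eta),\qquad z^1_\eta=R_\eta\wh z(\eta),\qquad a_\eta=|\wh z(\eta)|=|\wh u(\eta)|,\qquad y_\xi=\pi_\xi\cdot\wh z(\xi).
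\]
Then $\wh u(\eta)=z^0_\eta+q_\eta z^1_\eta$ and $\wh u_3(\xi)=q_\xi y_\xi$, so $|y_\xi|=|\wh u_3(\xi)|$. By \eqref{eq:z} and \eqref{eq:Bhat}, with $\lambda=\nu|\xi|^2$,
\begin{equation}\label{eq:y}
 \dot y_\xi+\lambda y_\xi=q_\xi^{-1}\pi_\xi\cdot\wh f(\xi)+\sum e^{i\beta\Theta\cdot W_t}g,\qquad g=-i\,(z^\eps_\eta\cdot\xi)(\pi_\xi\cdot z^{\eps'}_\zeta).
\end{equation}
The sum runs over the triads with output $\xi$, and it converges absolutely.

Write $y=y^{\rm lin}+y^{\rm nl}$, where $y^{\rm lin}$ carries the datum and the force. The usual estimate for the heat equation gives
\[
 \int_{t_0\wedge\tau}^\tau\sum_\xi|\xi|^4|y_\xi^{\rm lin}|^2\rd t\lesssim\norm{\nabla e^{\nu t_0\Delta}u_0}_2^2+\cE .
\]
Define $\cN(y)^2=\E\int_0^\tau\sum_{\xi\in\cZ_N}|y_\xi|^2\rd t$. It suffices to prove that
\begin{equation}\label{eq:goal}
 \cN(y^{\rm nl})\lesssim N^{-11/7}\log(2N)\qquad\text{for all }N.
\end{equation}
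For $N<N_0$ this follows from \eqref{eq:budget} and the bound on $y^{\rm lin}$ in $L^2_t\ell^2$, so let $N\ge N_0$.

We write $L^r\ell^2$ for $L^r(0,\tau;\ell^2(\cZ_N))$. Suppose that $\rd w_\xi+\lambda w_\xi\rd t=(F_\xi+H_\xi)\rd t+G_\xi\cdot\rd W$ with adapted coefficients. Young's and Minkowski's inequalities and the It\^o isometry give
\begin{equation}\label{eq:linear}
 \cN(w)^2\lesssim\E\Bigl[N^{-4}\norm F_{L^2\ell^2}^2+N^{-2}\bigl(\norm{w(0)}_{\ell^2}^2+\norm H_{L^1\ell^2}^2+\norm G_{L^2\ell^2}^2\bigr)\Bigr].
\end{equation}
We split the triads into groups and apply \eqref{eq:linear} to the contribution of each group to $y^{\rm nl}$.

\emph{Step 2: Size of the coefficients.} For a triad, let $m$ be the shorter of $\eta$ and $\zeta$, with $m=\eta$ in case of a tie. Each pair $(\xi,m)$ comes from at most eight triads. Since $|\xi\times m|=|\xi\times(\xi-m)|$,
\begin{equation}\label{eq:sines}
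 \sin(\xi,\xi-m)=\frac{|m|}{|\xi-m|}\sin(\xi,m)\le\sin(\xi,m).
\end{equation}
Both $z^\eps_\eta$ and its time derivative are orthogonal to $\eta$. Hence $|z^\eps_\eta\cdot\xi|\le|\xi|\sin(\xi,\eta)a_\eta$, and similarly for the derivative. Together with $|\pi_\xi|=|\xi_h|/|\xi|$, this yields
\begin{equation}\label{eq:g}
 |g|\le\chi\,a_ma_{\xi-m},\qquad|\dot g|\le\chi\,(d_ma_{\xi-m}+a_md_{\xi-m}),
\end{equation}
where $\chi=\chi(\xi,m)$ and, by \eqref{eq:z},
\begin{equation}\label{eq:d}
 d_\eta:=|\del_t\wh z(\eta)|\le\nu|\eta|^2a_\eta+|\wh{\cB(u)}(\eta)|+|\wh f(\eta)| .
\end{equation}
If $\xi\in\cZ_N$ and $m\in\cZ_L$, then $L^*/2\le|\xi-m|\le4L^*$. We let $a'$ and $d'$ be the restrictions of $a$ and $d$ to this range. By \eqref{eq:budget},
\begin{equation}\label{eq:aa}
 \sup_t\norm a_{\ell^2}\lesssim1,\qquad\Bigl(\int\norm{a'}_{\ell^2}^2\rd t\Bigr)^{1/2}\lesssim N^{-1}.
\end{equation}

\emph{Step 3: Very high inputs.} Consider together all triads with $m\in\cZ_L$ and $L>N^{8/5}$. Both inputs are longer than $N^{8/5}$, and $\chi\le2N$. For each $\xi$, their sum in \eqref{eq:y} is therefore $\lesssim N^{1-16/5}\norm{\nabla u}_2^2$. Since $\cZ_N$ has at most $CN^3$ points, the $L^1\ell^2$-norm of this sum is $\lesssim N^{5/2-16/5}$. By \eqref{eq:linear}, the contribution to $\cN(y^{\rm nl})$ is $\lesssim N^{-17/10}$.

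There remain $O(\log2N)$ values $L\le N^{8/5}$. We fix one of them and show that it contributes $\lesssim N^{-11/7}$.

\emph{Step 4: Slow triads.} If $\chi\le\gamma$, then $\chi=k(\xi,m)$. By \eqref{eq:g}, \eqref{eq:bilinear} and \eqref{eq:aa}, the sum over these triads has $L^2\ell^2$-norm $\lesssim\Gamma N^{-1}$. By \eqref{eq:linear} and \eqref{eq:Gamma}, its contribution is $\lesssim\Gamma N^{-3}\le N^{-11/7}$.

\emph{Step 5: Fast triads.} Let $\chi>\gamma$. By \eqref{eq:nr} and \eqref{eq:sines},
\[
 |\Theta|\ge\kappa N\chi^2\,\frac L{4L^*}=\frac\kappa4N^{4/3}\Bigl(\frac\chi\gamma\Bigr)^2 .
\]
Put $c=2/(\beta^2|\Theta|^2)$. Since $k=\gamma^2/\chi$ and $\chi/\gamma>1$,
\begin{equation}\label{eq:c}
 c\,|\Theta|\,\chi\lesssim N^{-4/3}k,\qquad c\,\chi\lesssim N^{-8/3}k .
\end{equation}
The function $g$ is adapted and absolutely continuous. With $\psi=e^{i\beta\Theta\cdot W_t}$, It\^o's formula gives
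\begin{equation}\label{eq:trick}
 \psi g\rd t=-\rd(c\psi g)+c\psi\dot g\rd t+i\beta c\psi g\,\Theta\cdot\rd W_t .
\end{equation}
Summing over the finitely many fast triads with output $\xi$, we define
\[
 h_\xi=\sum c\psi g,\qquad H_\xi=\sum c\psi\dot g,\qquad G_\xi=\sum i\beta c\psi g\,\Theta .
\]
If $w$ is the contribution of these triads to $y^{\rm nl}$, then
\[
 \rd(w+h)+\lambda(w+h)\rd t=(\lambda h+H)\rd t+G\cdot\rd W,\qquad(w+h)(0)=h(0).
\]
By \eqref{eq:g}, \eqref{eq:c}, \eqref{eq:bilinear} and \eqref{eq:aa}, we have almost surely
\[
 \norm h_{L^2\ell^2}\lesssim N^{-11/3}\Gamma,\qquad\norm{h(0)}_{\ell^2}\lesssim N^{-8/3}\Gamma,\qquad\norm G_{L^2\ell^2}\lesssim N^{-7/3}\Gamma,
\]
and
\[
 \norm H_{L^1\ell^2}\lesssim N^{-8/3}\Gamma\int\bigl(\norm d_{\ell^2(\cZ_L)}\norm{a'}_{\ell^2}+\norm a_{\ell^2(\cZ_L)}\norm{d'}_{\ell^2}\bigr)\rd t .
\]
We estimate the integrand by \eqref{eq:d}. The viscous terms contribute $\lesssim(L/L^*+L^*/L)\norm{\nabla u}_2^2$. The force contributes $\lesssim\norm f_2\norm{\nabla u}_2$. By \eqref{eq:conv1}, the $\ell^2$-norm of $\wh{\cB(u)}$ over $|\eta|\le4L^*$ is $\lesssim(L^*)^{1/2}\norm{\nabla u}_2^2$, so the convection contributes $\lesssim(L^*)^{1/2}\norm{\nabla u}_2^2\norm u_2$. Using \eqref{eq:budget} and \eqref{eq:Gamma}, we obtain
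\[
 \norm H_{L^1\ell^2}\lesssim N^{-8/3}\Gamma\bigl(L^*/L+(L^*)^{1/2}\bigr)\lesssim N^{-8/3+41/20}.
\]
Now \eqref{eq:linear}, applied to $w+h$, yields
\[
 \cN(w)\lesssim N^{-10/3}\Gamma+N^{-11/3+41/20}\lesssim N^{-97/60}.
\]
Since $\frac{97}{60}>\frac{11}7$ and $\frac{17}{10}>\frac{11}7$, Steps 3--5 prove \eqref{eq:goal}.
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The examples (i) and (ii) are non-resonant by Lemma~\ref{lem:nr}. Fix $T<\infty$ and $s\in(\frac32,\frac{11}7)$.

(a) By \eqref{eq:energy}, the bound \eqref{eq:budget} holds for $\tau=\tau_n\wedge T$, with a constant $\cE$ which does not depend on $n$. Proposition~\ref{prop:smooth} with $t_0=0$ and monotone convergence give
\[
 \E\int_0^{\tau_*\wedge T}\norm{u_3}_{H^s}^2\rd t<\infty .
\]
By Lemma~\ref{lem:cont}(a), the integral is infinite on $\{\tau_*\le T\}$. This event therefore has probability zero. As $T$ is arbitrary, (a) follows.

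(b) The energy inequality gives \eqref{eq:budget} with $\tau=T$. Applying Proposition~\ref{prop:smooth} for rational $0<t_0<T$, we see that $u_3\in L^2_{\rm loc}((0,\infty);H^s)$ almost surely. Fix such a path. For almost every $t_0>0$, we have $z(t_0)\in H^1_\sigma$, and the energy inequality holds from $t_0$ on. Let $\tilde z$ be the maximal strong solution of the equation in \eqref{eq:z} with $\tilde z(t_0)=z(t_0)$.

The weak--strong uniqueness argument of Serrin \cite{Ser} applies to \eqref{eq:z}, because the form $(\cB(Q_ta,Q_ta'),Q_ta'')$ is antisymmetric in its last two arguments and obeys the usual bounds. Indeed, $\del_tz\in L^2_{\rm loc}H^{-2}$, so we may test the equation for $z$ with $\tilde z$ and conversely. Combining the result with the energy relations, we obtain for $w=z-\tilde z$
\[
 \norm{w(t)}_2^2+2\nu\int_{t_0}^t\norm{\nabla w}_2^2\le2\int_{t_0}^t|(\cB(Qw,Q\tilde z),Qw)|\le\int_{t_0}^t\bigl(\nu\norm{\nabla w}_2^2+C\norm{\nabla\tilde z}_2^4\norm w_2^2\bigr).
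\]
Hence $z=\tilde z$ as long as $\tilde z$ exists. By Lemma~\ref{lem:cont}(a), started at $t_0$, the solution $\tilde z$ is global. Since $t_0$ can be taken arbitrarily small, (b) follows.
\end{proof}

\subsection{A deterministic counterpart}
At a slightly higher order, the Brownian motion can be replaced by $W_t=t$. This gives a linear conservative analogue of the one-component damping studied in \cite{BK}.

\begin{prop}\label{prop:det}
Let $d\ge13$ be odd. For almost every real homogeneous polynomial $p$ of degree $d$, the equation
\[
 \del_tu+\cB(u)-\nu\Delta u=f+\beta\,\PP(p(\nabla)u_3\bfe_3)
\]
has a global strong solution for all $\nu,\beta>0$, $u_0\in H^1_\sigma$ and $f\in L^2_{\rm loc}([0,\infty);L^2_\sigma)$.
\end{prop}
\begin{proof}
Section~\ref{sec:local} and Steps 1--4 above apply with $W_t=t$. In Step 5, we take $c=i/(\beta\Theta)$, so that \eqref{eq:trick} holds without its last term. By \eqref{eq:nr-d}, fast triads satisfy $|\Theta|\gtrsim N^{10/3}(\chi/\gamma)^2$. Thus $|c|\chi\lesssim N^{-8/3}k$, which is the only bound on $c$ needed for $h$ and $H$. The rest of the proof is unchanged.
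\end{proof}

\section{It\^o one-component noise}\label{sec:ito}

In this section, $u$ is the maximal strong solution of \eqref{eq:ito}, $\norm{\nabla u_0}_2\le M$, and constants depend only on $\nu$ and $M$. We write $u=b+v+e$. Here $b$ is the reference flow, $v$ is the linear poloidal response to $\cR u_0$ and to the source generated by $b$, and $e$ is the error. We use the norms
\[
 |a|_r=\sum_\xi|\xi|^r|\wh a(\xi)|,\qquad X_r(a)=|\cR a|_r+|\cS a|_r\le\sqrt2\,|a|_r .
\]
They satisfy $\norm a_\infty\le|a|_0$ and $|a|_r\le C\norm a_{H^s}$ for $s>r+\frac32$. By \eqref{eq:Bhat},
\begin{equation}\label{eq:wiener}
 |\cB(a,a')|_{-1}\le|a|_0|a'|_0,\qquad|\cB(a)|_{-2/3}\le2|a|_{1/3}|a|_0\le C\norm{\Delta a}_2^2 .
\end{equation}

\subsection{The reference flow}
The next lemma is a variant for $H^1$ data of the reference bounds in \cite{BK}.

\begin{lem}\label{lem:ref}
The system \eqref{eq:ref} has a unique global strong solution. It satisfies $b=\cS b$ and $\int_0^\infty\norm{\Delta b}_2^2\rd t\le C$.
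\end{lem}
\begin{proof}
Local existence follows as in Proposition~\ref{prop:local}, and $\cR b$ solves the heat equation with zero datum. Hence $b=\cS b$, and \eqref{eq:energy} and \eqref{eq:balances} hold for $b$ with $f=0$. Since $b_3=0$, the estimate \eqref{eq:conv2} gives $E_h\le M^2$. The second inequality in \eqref{eq:gronwall} becomes $E'+\nu D\le CM^4E$, and $\int E\rd t\le M^2/(2\nu)$ by \eqref{eq:energy}.
\end{proof}

\subsection{Mode-wise majorants}
Consider the linear equation
\begin{equation}\label{eq:a}
 \rd a=(\nu\Delta a+G)\rd t+\beta Ka\rd W_t,\qquad a(0)=a_0,
\end{equation}
up to a stopping time $\tau$, with an adapted divergence-free source $G$. With $q_\xi$ from \eqref{eq:q}, define
\[
 m_\xi(t)=e^{-\nu|\xi|^2t}q_\xi(t)|R_\xi\wh a_0(\xi)|+\int_0^te^{-\nu|\xi|^2(t-t')}\frac{q_\xi(t)}{q_\xi(t')}\,|R_\xi\wh G(\xi,t')|\rd t'.
\]
Define $n_\xi$ in the same way, with $S_\xi$ in place of $R_\xi$ and $1$ in place of $q_\xi$. We call $Y_\varrho=\sum_\xi|\xi|^\varrho(m_\xi+n_\xi)$, $\varrho\in\R$, the \emph{majorants} of $a$. By variation of constants, $|a|_\varrho\le Y_\varrho$. By H\"older's inequality, $Y_\varrho$ is log-convex in $\varrho$.

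\begin{lem}\label{lem:major}
Suppose that $X_r(a_0)+\int_0^tX_r(G)\rd t'<\infty$ for all $t<\tau$. Then $Y_r$ is continuous on $[0,\tau)$, and
\begin{equation}\label{eq:major}
 Y_r(t)+\nu\int_0^tY_{r+2}\rd t'=X_r(a_0)+\int_0^tX_r(G)\rd t'+\beta\int_0^t\sum_\xi|\xi|^r\mu_\xi m_\xi\rd W .
\end{equation}
\end{lem}
\begin{proof}
We have $\rd m_\xi=(-\nu|\xi|^2m_\xi+|R_\xi\wh G(\xi)|)\rd t+\beta\mu_\xi m_\xi\rd W$, and $n_\xi$ satisfies the analogous equation without noise. This gives \eqref{eq:major} for finite sums over $\xi$. Since $q_\xi^{\pm1}$ is locally bounded in time, uniformly in $\xi$, the series for $Y_r$ converges locally uniformly on $[0,\tau)$. We pass to the limit by monotone convergence in the Lebesgue integrals and by dominated convergence in the stochastic integral, whose integrand is at most $Y_r$.
\end{proof}

\subsection{The linear response}
Let $v$ solve \eqref{eq:a} on $[0,\infty)$ with $a_0=\cR u_0$ and $G=-\cR\cB(b)$. Denote its majorants by $Z_\varrho$, and put $\mathbf z=\norm{Z_0}_{L^2(0,\infty)}$.

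\begin{lem}\label{lem:linear}
For all $x>0$, we have $\bP(\mathbf z>x)\le C\beta^{-1/9}x^{-1}$.
\end{lem}
\begin{proof}
We apply Lemma~\ref{lem:major} with $r=-\frac23$. By \eqref{eq:wiener} and Lemma~\ref{lem:ref}, the first two terms on the right-hand side of \eqref{eq:major} are bounded by a constant $\kappa_0=\kappa_0(\nu,M)$. If $I$ denotes the stochastic integral, then
\begin{equation}\label{eq:Z}
 Z_{-2/3}(t)+\nu\int_0^tZ_{4/3}\rd t'\le\kappa_0+I_t .
\end{equation}
In particular, $I\ge-\kappa_0$. Let $y\ge\kappa_0$ and $\theta=\inf\{t:I_t\ge y\}$. The martingale $I_{t\wedge\theta}$ has mean zero and takes values in $[-\kappa_0,y]$. Therefore $\bP(\theta<\infty)\le\kappa_0/y$ and $\E\langle I\rangle_\theta\le\kappa_0y$. Outside an event of probability $2\kappa_0/y$, we thus have $\sup_tI_t\le y$ and $\langle I\rangle_\infty\le y^2$.

On this good event, \eqref{eq:Z} and $Z_{1/3}^2\le Z_{-2/3}Z_{4/3}$ give $\norm{Z_{1/3}}_{L^2(0,\infty)}\le Cy$. Moreover, $n_\xi=0$ for all $\xi$, while $m_\xi=0$ unless $\xi_h\ne0$, in which case $\mu_\xi\ge|\xi|^{-2}$. Hence
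\[
 \beta^2\int_0^\infty Z_{-8/3}^2\rd t\le\langle I\rangle_\infty\le y^2 .
\]
Since $Z_0\le Z_{-8/3}^{1/9}Z_{1/3}^{8/9}$, H\"older's inequality in time yields $\mathbf z\le C\beta^{-1/9}y$. We have shown that $\bP(\mathbf z>C\beta^{-1/9}y)\le2\kappa_0/y$. For $y<\kappa_0$ this is trivial, and the lemma follows.
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem~\ref{thm:ito}]
Since $Kb=0$, the error $e=u-b-v$ solves \eqref{eq:a} on $[0,\tau_*)$ with $a_0=0$ and $G=\cB(b)-\cB(u)$. Let $Y_\varrho$ be its majorants. By \eqref{eq:wiener}, $X_{-1}(G)\le C(\norm{\Delta u}_2^2+\norm{\Delta b}_2^2)$, so Lemma~\ref{lem:major} applies with $r=-1$. Expanding $\cB(b+v+e)$ and using \eqref{eq:wiener} again, we get
\[
 X_{-1}(G)\le2\sqrt2\,\bigl(|b|_0Z_0+Z_0^2+|b|_0Y_0+Y_0^2\bigr).
\]
Put $\rho=\nu/12$. As long as $Y_{-1}\le\rho$, the inequality $Y_0^2\le Y_{-1}Y_1$ implies
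\begin{equation}\label{eq:source}
 X_{-1}(G)\le\frac\nu2Y_1+\frac8\nu|b|_0^2\,Y_{-1}+2\sqrt2\,\bigl(|b|_0Z_0+Z_0^2\bigr).
\end{equation}

Define the stopping times
\[
 \sigma_1=\inf\Bigl\{t:\int_0^tZ_0^2\rd t'\ge1\Bigr\},\qquad\sigma_2=\inf\{t<\tau_*:Y_{-1}(t)\ge\rho\},\qquad\sigma=\sigma_1\wedge\sigma_2\wedge\tau_*,
\]
with $\inf\emptyset=\infty$. By Lemma~\ref{lem:ref}, $\int_0^\infty|b|_0^2\rd t\le C$. The deterministic weight $\exp(-\frac8\nu\int_0^t|b|_0^2\rd t')$ is therefore bounded below by a positive constant. We multiply the differential form of \eqref{eq:major} by this weight, insert \eqref{eq:source}, and integrate up to $\sigma\wedge\tau_n$. The stochastic integral has a bounded integrand and thus mean zero. We obtain
\begin{equation}\label{eq:error}
 \E\,Y_{-1}(\sigma\wedge\tau_n)+\E\int_0^{\sigma\wedge\tau_n}Y_1\rd t\le C\,\E\min\{1,\mathbf z\}\le C\beta^{-1/10}.
\end{equation}
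In the last step, we integrated the tail bound of Lemma~\ref{lem:linear}, which gives $C\beta^{-1/9}(1+\log\beta)$.

On $\{\sigma_1=\infty,\ \sigma_2<\infty\}$, we have $Y_{-1}(\sigma\wedge\tau_n)=\rho$ for all large $n$. By Fatou's lemma, this event has probability at most $C\beta^{-1/10}$. Moreover, $Y_0^2\le\rho Y_1$ before $\sigma$, so \eqref{eq:error} gives $\E\int_0^\sigma Y_0^2\rd t\le C\beta^{-1/10}$. By Markov's inequality and Lemma~\ref{lem:linear}, outside an event of probability $C\delta^{-1}\beta^{-1/10}$ we have
\[
 \mathbf z^2\le\delta/4,\qquad\sigma_1=\sigma_2=\infty,\qquad\int_0^{\tau_*}Y_0^2\rd t\le\delta/4 .
\]
On this good event, $\norm{u-b}_\infty\le Z_0+Y_0$ implies $\int_0^{\tau_*}\norm{u-b}_\infty^2\rd t\le\delta$. In particular, $\int_0^{\tau_*}\norm u_\infty^2\rd t<\infty$, and Lemma~\ref{lem:cont}(b) shows that $\tau_*=\infty$.
\end{proof}

\end{document}
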